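\documentclass[12pt, letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{natbib}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}

\title{The Resolution Limit of Meta-Analysis: Shortest Distribution-Free Confidence Intervals for the True Effect Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Meta-analysts want to report the proportion of harmful effects and the quantiles of the true effects without assuming that those effects are normal. This paper determines, asymptotically, how precise such reports can be. For every effect distribution with a positive continuous density $g$ at a threshold $t$, and every set of within-study variances bounded away from zero and infinity, a single number $\Omega_N$ governs distribution-free inference near $t$. The shortest valid confidence interval has length $2\pi g(t)/\Omega_N$ for the tail probability and $2\pi/\Omega_N$ for the quantile. More generally, the best confidence bound for a local feature is the value of a Beurling--Selberg extremal problem that does not depend on the distribution. One likelihood-based confidence set, valid at every sample size, attains all of these limits. We evaluate $\Omega_N$ exactly for normal, normal mixture, heavy-tailed and bounded effects, and up to constants for log-normal effects. Under normality the optimal length is an explicit function of $I^2$ divided by $\sqrt{\log N}$. Any method with intervals of smaller order has worst-case coverage tending to zero. Unknown dependence within clusters of moderate size costs nothing to first order.
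\end{abstract}

\section{Introduction}

When effects vary widely across studies, their mean answers few practical questions. A decision maker also wants to know how often an intervention does harm and how poor its weakest results are. These are questions about the distribution $G$ of the true effects. The usual answers assume that $G$ is normal \citep{Mathur2019}. The nonparametric percentile intervals of \citet{Wang2010} avoid this assumption, but they are justified by letting the individual studies grow, so that sampling error becomes negligible.

\citet{Sui2026} recently proposed estimating $G$ by a Penalized Gaussian Mixture (PGM), with Delta-method intervals for tail probabilities. Their simulations with normal, log-normal and bimodal effects are encouraging, and they identify inference and the choice of grid resolution as topics needing further work. Behind their proposal lies a basic question. If nothing is assumed about the shape of $G$, how much can $N$ studies establish about it, and which procedure establishes that much?

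Deconvolution theory gives worst-case answers. Minimax rates over smoothness classes are logarithmic in $N$ \citep{Carroll1988, Fan1991, Dattner2011}, and the theory extends to unequal variances \citep{Delaigle2008}. Exact constants are known for density estimation over certain supersmooth classes \citep{Butucea2008}. Without smoothness, the minimax Wasserstein rate is $(\log N)^{-1/2}$, improving to $\log\log N/\log N$ under bounded support \citep{Dedecker2013, Wu2020}. The square-root logarithm also governs the stability of Cram\'er's theorem \citep{Sapogov1951, Maloshevskii1968}. Recent work obtains faster rates when $G$ has a Gaussian component \citep{Kim2026} or separated atoms \citep{Nguyen2026}, and error bounds for estimators of an arbitrary distribution function \citep{Mynbaev2026}. Closest to our aim, \citet{Ignatiadis2022} construct valid intervals for functionals of $G$ by optimizing over a confidence set for the marginal distribution. General theory relates optimal lengths to a modulus of continuity \citep{Donoho1991, Juditsky2009, Cai2013}, but leaves that modulus to be found. To our knowledge, the best achievable length for a tail probability has not been determined at any continuous $G$, including the normal.

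In this paper we determine it at every $G$ that has a positive continuous density at the threshold, with no condition on the rest of the distribution. The main result, Theorem~\ref{thm:universal}, is a universality theorem. After magnification by a factor $\Omega_N$, the limits of inference near the threshold are the same for all such $G$ and all configurations of variances in a fixed compact subset of $(0,\infty)$. A single confidence set attains these limits, and Theorem~\ref{thm:length} gives the resulting interval lengths. For example, suppose that $G=\mathcal N(\mu,\tau^2)$, that all studies have variance $v$, and that $I^2=\tau^2/(\tau^2+v)$. Then the shortest distribution-free interval for $P(\theta\le t)$ has length asymptotic to
\begin{equation}\label{eq:normal}
\pi\,\phi\Big(\frac{t-\mu}{\tau}\Big)\sqrt{\frac{2\gamma\artanh\gamma}{\log N}},
\qquad \gamma=\sqrt{1-(I^2)^2}.
\end{equation}
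For log-normal effects the order is instead $(\log N)^{-3/4}$.

Several ingredients are borrowed. The confidence set combines the projection idea of \citet{Ignatiadis2022} with the likelihood-ratio argument of \citet{Wasserman2020} and the normalization of \citet{Shtarkov1987}. Convex duality and complex analysis were used together for related problems by \citet{Polyanskiy2019}. Our intervals are noisy counterparts of the Chebyshev--Markov bounds from moments \citep{Lindsay2000}, and rescaling to entire functions of exponential type is familiar from orthogonal polynomials \citep{Lubinsky2008}. The main new step is Theorem~\ref{thm:linear}. It shows that the extremal growth of estimable functions is both subharmonic and nearly superharmonic, which is why no tail conditions are needed.

\section{Method}

\subsection{Random-Effects Meta-Analysis with an Unrestricted Distribution}

We observe independent effect estimates
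\[
Y_i\mid\theta_i\sim\mathcal N(\theta_i,v_i),\qquad \theta_i\sim G,\qquad i=1,\dots,N,
\]
with known variances $v_i$. Write $G(t)=P(\theta\le t)$ and let $P_G$ be the law of the data. An interval for a functional of $G$ is \emph{honest} if its coverage is at least $1-\alpha$ under every probability distribution $G$ on $\R$. We require honesty everywhere and study length at a fixed $G$ and threshold $t$, under two conditions.
\begin{itemize}
\item[(A1)] The variances, which may change with $N$, lie in a fixed interval $[\underline v,\overline v]\subset(0,\infty)$.
\item[(A2)] In a neighborhood of $t$, $G$ has a density $g$ that is continuous and positive at $t$.
\end{itemize}

Throughout, $L=\log N$ and $\phi_v$ is the $\mathcal N(0,v)$ density. The density and distribution function of $Y_i$ are $f_i=G*\phi_{v_i}$ and $F_i$. Tildes denote the same objects under a competing distribution $\tG$. Complex numbers are written $z=x+\ii y$. The positive constants $c$ and $C$ may change from line to line and do not depend on $N$.

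\subsection{A Confidence Set for the True Effect Distribution}

For an integer $j$, clip each $Y_i$ to the interval $[j,j+1]$. The clipped observation has density $p^j_{G,i}$ with respect to Lebesgue measure on the interval plus unit masses at its endpoints. This density equals $f_i$ in the interior, $F_i(j)$ at $j$, and $1-F_i(j+1)$ at $j+1$. Let $p^j_G=\prod_i p^j_{G,i}$ be the clipped likelihood and put $S_N=\int\sup_G p^j_G$. By translation invariance, $S_N$ does not depend on $j$. Define
\[
\cC_N=\Big\{\tG:\ p^j_{\tG}\ \ge\ \frac{\alpha}{2NS_N}\,\sup_{G'}p^j_{G'}\ \text{ at the data, for } j=-N,\dots,N-1\Big\}.
\]
This set is convex and involves no smoothing parameter. The range of a functional over $\cC_N$ gives an interval for that functional. Clipping is what allows arbitrarily heavy tails.

Let $H_{ij}^2(G,\tG)=\int\{(p^j_{G,i})^{1/2}-(p^j_{\tG,i})^{1/2}\}^2$. We call $\tG$ \emph{close} to $G$ if $\sum_iH_{ij}^2(G,\tG)\le L^4$ for all $j=-N,\dots,N-1$.

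\begin{theorem}[Coverage and Concentration]\label{thm:set}
For every $N$, all positive variances and every $G$, we have $P_G(G\in\cC_N)\ge1-\alpha$. Under \textup{(A1)}, if $\alpha\ge1/N$, then with $P_G$-probability tending to one every member of $\cC_N$ is close to $G$.
\end{theorem}

\begin{proof}
The function $q^j=\sup_{G'}p^j_{G'}/S_N$ is a probability density. Markov's inequality gives $P_G(q^j/p_G^j>2N/\alpha)\le\alpha/(2N)$, and a union bound proves coverage.

Fix $j$. As functions of $(u,v)$, the density and distribution function of $G'*\phi_v$ at $u$ extend analytically to a fixed complex neighborhood of $[j,j+1]\times[\underline v,\overline v]$. They are bounded there uniformly in $G'$ and $j$. Expand them to degree $O(L)$ on finitely many bidiscs, and round the $O(L^2)$ coefficients to $O(L)$ digits. This yields distributions $G_1,\dots,G_M$, with $\log M\le CL^3$, such that every $G'$ satisfies $|p^j_{G',i}-p^j_{G_k,i}|\le N^{-2}$ for some $k$ and all $i$. In particular $S_N\le M(1+3N^{-2})^N\le e^{CL^3}$.

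Suppose that $\tG\in\cC_N$ and $\sum_iH^2_{ij}(G,\tG)>L^4$. For large $N$, its approximant $G_k$ satisfies
\[
\sum_iH^2_{ij}(G,G_k)>L^4/3,\qquad
\prod_i\frac{p^j_{G_k,i}+N^{-2}}{p^j_{G,i}}\ge e^{-CL^3}.
\]
For any $k$ with the first property, apply Markov's inequality to the square root of the product. The second property then has probability at most
\[
e^{CL^3}\prod_i\big\{1-H_{ij}^2(G,G_k)/2+\sqrt3/N\big\}\le \exp(CL^3-L^4/6).
\]
A union bound over $k$ and $j$ completes the proof. This is the bracketing argument of \citet{Wong1995}.
\end{proof}

\subsection{The Resolving Frequency}

We now define the scale at which the data stop being informative. Let $\cE$ consist of the functions
\[
U=c_0+\sum_{i=1}^N\psi_i*\phi_{v_i},\qquad |\psi_i|\le1,\qquad \sum_{i=1}^N\int\psi_i^2f_i\le1,
\]
where $c_0$ is any real constant and the $\psi_i$ are real. For such a function, $c_0+\sum_i\psi_i(Y_i)$ is an unbiased estimator of $\int U\,dG$ with variance at most one. Each $U\in\cE$ is entire and is bounded on $\R$. Put
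\[
\cP=\Big\{U\in\cE:\ U\ge0\text{ on }\R,\ \int U\,dG\le1\Big\},\qquad
\beta(z)=\sup_{U\in\cP}\log|U(z)|.
\]
The \emph{resolving frequency} at $t$ is
\[
\Omega_N=L^{1/4}\,\beta(t+\ii L^{-1/4}).
\]
The name reflects the fact that a wave of frequency $\omega$ grows like $e^{\omega y}$ away from the real axis. For comparison, define $T_N>0$ by $\sum_i\exp(-v_iT_N^2)=1$. Under (A1), $T_N\asymp\sqrt L$.

In the proofs we translate so that $t=0$ and write $\Omega=\Omega_N$. We fix $r\le1/4$ such that $g(0)/2\le g\le2g(0)$ on $[-4r,4r]$. The Poisson kernel is $\Pi_y(x)=y/\{\pi(x^2+y^2)\}$.

Three elementary facts will be used repeatedly. First, $G$ has mass on both sides of zero, so
\begin{equation}\label{eq:q}
q_i(u):=f_i(u)e^{u^2/2v_i}=\int e^{xu/v_i}\phi_{v_i}(x)\,dG(x)\ge c .
\end{equation}
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:eval}
|\psi*\phi_{v_i}(z)|\le C\|\psi\|_{L^2(f_i)}\,e^{|z|^2/2v_i}.
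\end{equation}
Second, for $U\in\cP$ we may center each $\psi_i$ under $f_i$ and then add $N^{-1}\int U\,dG$ to it. This gives
\begin{equation}\label{eq:growth}
U=\sum_i\psi_i*\phi_{v_i},\qquad \sum_i\int\psi_i^2f_i\le2,\qquad |U(z)|\le C\sqrt N\,e^{|z|^2/2\underline v}.
\end{equation}
Since $1\in\cP$, it follows that $\beta$ is continuous and subharmonic, with $0\le\beta\le CL$ on bounded sets.

Third, the admissible vectors $(\psi_1,\dots,\psi_N)$ form a convex, weak-$*$ compact subset of $(L^\infty)^N$. We may therefore use the minimax theorem of \citet{KyFan1953}. It states that the maximum over a compact convex set and the infimum over a convex set can be exchanged for a function that is affine in each argument and continuous in the first.

\begin{lemma}[Half-Disc Bound]\label{lem:disc}
Let $\Psi$ be bounded and analytic on $\{|z|<\rho,\ y>0\}$. Suppose that $\log|\Psi|\le ay+b$ on the semicircle, where $a\in\R$ and $b\ge0$. Then for $|z|\le\rho/2$ and $y>0$,
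\[
\log|\Psi(z)|\le(a+Cb/\rho)\,y+\log\Big(1+\int_{-\rho}^{\rho}\Pi_y(x-s)|\Psi(s)|\,ds\Big).
\]
\end{lemma}

\begin{proof}
By reflection, harmonic measure at $z$ has density
\begin{equation}\label{eq:kernel}
\frac{2(\rho^2-|z|^2)\,y\,\Ima\zeta}{\pi\rho\,|\zeta-z|^2\,|\bar\zeta-z|^2}
\end{equation}
on the semicircle, which therefore has mass at most $Cy/\rho$. On the diameter, harmonic measure is dominated by $\Pi_y(x-s)\,ds$. Integrate the subharmonic function $\log|\Psi|-ay$ against harmonic measure and apply Jensen's inequality on the diameter.
\end{proof}

\begin{lemma}[Division]\label{lem:division}
Let $U\in\cE$ and $|z|\le1$, and put $U_z(s)=\{U(s)-U(z)\}/(s-z)$. Then $U_z=\sum_i\chi_i*\phi_{v_i}$ for complex functions $\chi_i$ with
\[
(1+|u|)\,|\chi_i(u)|\le C,\qquad \sum_i\int(1+|u|)^2|\chi_i(u)|^2f_i(u)\,du\le C .
\]
In particular, the real and imaginary parts of $U_z$ belong to $C\cE$.
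\end{lemma}

\begin{proof}
Consider one term $\psi*\phi_v$ and drop the index $i$. Put $\psi_0=\psi-\psi*\phi_v(z)$. We have $|\psi_0|\le C$, and $\|\psi_0\|_{L^2(f)}\le C\|\psi\|_{L^2(f)}$ by \eqref{eq:eval}. Define
\[
\chi(u)=\frac1v\int_u^\infty\psi_0(w)\frac{\phi_v(w-z)}{\phi_v(u-z)}\,dw
=-\frac1v\int_{-\infty}^u\psi_0(w)\frac{\phi_v(w-z)}{\phi_v(u-z)}\,dw .
\]
This function solves the equation $(u-z)\chi-v\chi'=\psi_0$ of \citet{Stein1972}. Gaussian integration by parts gives $(s-z)\,\chi*\phi_v(s)=\psi_0*\phi_v(s)$, as required.

For $0\le u\le w$, the ratio in the integrand has modulus at most $\exp\{-(w^2-u^2)/2v+(w-u)/v\}$. Splitting the integral in \eqref{eq:q} at zero shows that $q(u)\le q(w)+C\le Cq(w)$. Hence $\sqrt{f(u)}\le C\sqrt{f(w)}\,e^{(w^2-u^2)/4v}$, and for $u\ge0$,
\[
(1+u)|\chi(u)|\sqrt{f(u)}\le C\int_u^\infty(1+u)\,e^{-(1+u)(w-u)/2v}\,|\psi_0(w)|\sqrt{f(w)}\,dw .
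\]
The same bound holds with both square roots omitted. The kernel has bounded integrals in $w$ and in $u$; for the latter, split at $u=w/2$. This gives the uniform bound, and Schur's test gives the $L^2$ bound. The case $u\le0$ is symmetric.
\end{proof}

The next theorem shows that the single number $\Omega_N$ describes $\beta$ throughout a neighborhood of $t$.

\begin{theorem}[Linear Growth]\label{thm:linear}
Under \textup{(A1)} and \textup{(A2)}, $(1-o(1))T_N\le\Omega_N\le CL$. For every $\varepsilon>0$ there is $\rho\in(0,r/8]$ such that, for all large $N$,
\begin{equation}\label{eq:linear}
|\beta(z)-\Omega_Ny|\le\varepsilon\,\Omega_Ny+C\log L\qquad(|z-t|\le2\rho,\ y\ge0).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the real axis.} Every $U\in\cP$ has $\int_{-4r}^{4r}U\le C$. Lemma~\ref{lem:disc} and symmetry give $\log|U(z)|\le CL|y|+\log(1+C/|y|)$ for $|z|\le2r$. Averaging $\log|U|$ over circles of radius $1/L$ yields
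\begin{equation}\label{eq:axis}
\beta(z)\le C\log L\qquad(|x|\le r,\ |y|\le1/L).
\end{equation}

\emph{Step 2: a dual function.} Let $\mathcal D=\{|z-\ii/L|<r,\ y>1/L\}$. Fix $z_0\in\mathcal D$ and put $b=e^{\beta(z_0)}$. For $U\in\cE$, the function $W=\sup_\R U-U$ is a nonnegative member of $\cE$. Therefore $|\Ima U(z_0)|\le|W(z_0)|\le b\max(1,\int W\,dG)$, and
\[
\inf_{\tG}\Big\{\frac{\Ima U(z_0)}b-\int U\,d(\tG-G)\Big\}=\frac{\Ima U(z_0)}b-\int W\,dG\le1 .
\]
By the minimax theorem and the symmetry of $\cE$, there is a distribution $G_0$ for which the linear functional
\[
\Lambda(W)=\int W\,d(G_0-G)-\frac{W(z_0)-W(\bar z_0)}{2\ii b}
\]
satisfies $|\Lambda|\le2$ on $\cE$. It follows that $\int U\,dG_0\le4$ for $U\in\cP$.

Define $\Psi(z)=(z-z_0)\,\Lambda\big(1/(\cdot-z)\big)$. This function extends analytically to the upper half-plane, with $|\Psi(z_0)|=1/(2b)$. For $U\in\cP$,
\[
U(z)\Psi(z)=(z-z_0)\big\{\Lambda\big(U/(\cdot-z)\big)-\Lambda(U_z)\big\}.
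\]
Lemma~\ref{lem:division} gives $|\Lambda(U_z)|\le C$. Since $|U(z_0)|\le b$, the other term in braces is at most $5/y+1/|z-z_0|$ in modulus. Taking the supremum over $U$ gives
\begin{equation}\label{eq:dual}
\log|\Psi(z)|\le\log(CL)-\beta(z)\qquad(z\in\overline{\mathcal D}).
\end{equation}

\emph{Step 3: near-harmonicity.} Let $\beta_0$ be the bounded harmonic function on $\mathcal D$ with boundary values $\beta$ on the semicircle and $0$ on the diameter. Subharmonicity and \eqref{eq:axis} give $\beta\le\beta_0+C\log L$. By \eqref{eq:dual} and $\beta\ge0$, the subharmonic function $\log|\Psi|+\beta_0$ is at most $\log(CL)$ on the boundary. Evaluating it at $z_0$ gives $\beta_0(z_0)\le\beta(z_0)+\log(2CL)$. Since $z_0$ was arbitrary,
\[
\beta=\beta_0+O(\log L)\quad\text{on }\mathcal D .
\]
The boundary values lie in $[0,CL]$. Formula \eqref{eq:kernel} therefore provides $\omega\in[0,CL]$ such that $\beta_0(z)=\omega(y-1/L)\{1+O(|z-\ii/L|)\}$ when $|z-\ii/L|\le r/2$. Together with \eqref{eq:axis}, this shows
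\begin{equation}\label{eq:omega}
\beta(z)=\omega y\{1+O(|z|)\}+O(\log L)\qquad(|z|\le r/4,\ y\ge0).
\end{equation}

\emph{Step 4: the slope.} The function $(1+\cos T_Nz)/2$ belongs to $\cP$, with $\psi_i(u)=\frac12e^{-v_iT_N^2/2}\cos T_Nu$. Hence $\beta(\ii y)\ge T_Ny-\log4$ and $\Omega\ge(1-o(1))T_N$. Evaluating \eqref{eq:omega} at $\ii L^{-1/4}$ now gives $\Omega/\omega\to1$, and the theorem follows.
\end{proof}

\subsection{The Universal Limit}

Let $h$ be a bounded function that has finitely many discontinuities and is constant near $+\infty$ and near $-\infty$. We call $\int h_N\,dG$, where $h_N(x)=h(\Omega_N(x-t))$, a \emph{local feature} of $G$. The tail probability $G(t)$ corresponds to $h=1_{(-\infty,0]}$. The Beurling--Selberg value of $h$ is
\[
B(h)=\inf\int_\R\{V(u)-h(u)\}\,du ,
\]
where $V$ ranges over entire functions of exponential type at most one that are real, bounded and at least $h$ on $\R$. It depends on neither $G$ nor the variances.

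\begin{theorem}[Universal Limit of Distribution-Free Inference]\label{thm:universal}
Assume \textup{(A1)} and \textup{(A2)}, and let $\alpha\ge1/N$.
\begin{itemize}
\item[(a)] There are distributions $G_N$ such that the total variation distance between $P_{G_N}$ and $P_G$ tends to zero and
\[
\int h_N\,d(G_N-G)\ge\{B(h)-o(1)\}\,\frac{g(t)}{\Omega_N}.
\]
\item[(b)] For every $\varepsilon>0$, with $P_G$-probability tending to one,
\[
\sup_{\tG\in\cC_N}\int h_N\,d(\tG-G)\le\{B(h)+\varepsilon\}\,\frac{g(t)}{\Omega_N}.
\]
\end{itemize}
\end{theorem}

Part (a) says that no method can exclude a deviation of this size, and part (b) says that $\cC_N$ excludes anything larger. Replacing $h$ by $-h$ treats deviations in the other direction.

\begin{proof}[Proof of (a)]
Put $d(\tG)=\sup_{U\in\cE}\int U\,d(\tG-G)$ and $H^2=\sum_i\int(\tilde f_i^{1/2}-f_i^{1/2})^2$. The functions
\[
\psi_i=\frac1{\max(1,H)}\cdot\frac{\tilde f_i^{1/2}-f_i^{1/2}}{\tilde f_i^{1/2}+f_i^{1/2}}
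\]
are admissible, so $d(\tG)\ge H^2/\max(1,H)$. The total variation distance between $P_{\tG}$ and $P_G$ is at most $H$. It therefore tends to zero if $d(\tG)$ does.

Define
\[
\Gamma_N=\sup_{\tG}\Big\{\int h_N\,d(\tG-G)-L\,d(\tG)\Big\}\ge0 .
\]
Choose $G_N$ within $1/N$ of the supremum. Then $d(G_N)\le C/L$ and $\int h_N\,d(G_N-G)\ge\Gamma_N-1/N$. It suffices to show that $b\ge B(h)$ whenever $\Omega\Gamma_N/g(0)\to b<\infty$ along a subsequence.

The minimax theorem gives
\[
\Gamma_N=\min_{U\in L\cE}\Big\{\sup_\R(h_N-U)-\int(h_N-U)\,dG\Big\}.
\]
Adding a constant to a minimizer produces $U_N\in L\cE$ with
\[
U_N\ge h_N,\qquad\int(U_N-h_N)\,dG=\Gamma_N\le C/\Omega .
\]
For large $N$ we have $(U_N+\|h\|_\infty)/L\in\cP$. Thus \eqref{eq:linear} gives $\log|U_N|\le(1+\varepsilon)\Omega y+C\log L$ on the half-disc of radius $2\rho$. On its diameter, $|U_N|\le\|h\|_\infty+(U_N-h_N)$, and the last term has Lebesgue integral at most $C/\Omega$. Since $\log L=o(\Omega)$, Lemma~\ref{lem:disc} yields
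\[
|U_N(w/\Omega)|\le C\big(1+|\Ima w|^{-1}\big)\,e^{(1+2\varepsilon)|\Ima w|}\qquad(|w|\le\rho\Omega).
\]
Averaging the logarithm over unit circles removes the factor in parentheses for $|w|\le\rho\Omega-1$.

By Montel's theorem, a subsequence of $U_N(\cdot/\Omega)$ converges locally uniformly to an entire function $V\ge h$. This function is bounded on $\R$, and it has type at most one because $\varepsilon$ was arbitrary. Fatou's lemma and the continuity of $g$ at zero give $B(h)\le\int(V-h)\le b$.
\end{proof}

\begin{proof}[Proof of (b)]
By Theorem~\ref{thm:set}, it suffices to prove $\limsup\,\Omega\int h_N\,d(\tG-G)\le g(0)B(h)$ for an arbitrary sequence $\tG=\tG_N$ of distributions close to $G$. Put $\Delta_i=\tilde f_i^{1/2}-f_i^{1/2}$. Closeness implies
\begin{equation}\label{eq:close}
\sum_i\int\frac{\Delta_i(u)^2}{1+|u|}\,du\le CL^5,\qquad
\frac1N\sum_i|\widetilde F_i(u)-F_i(u)|\le\frac{L^2}{\sqrt N}\quad(|u|\le N/2).
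\end{equation}
The first bound follows by summing over the unit intervals and using $\int\Delta_i^2\le2$ outside them. The second holds because total variation is at most Hellinger distance. Let $m(z)=\int(s-z)^{-1}dG(s)$, define $\widetilde m$ likewise, and put $D=\widetilde m-m$.

\emph{Step 1: comparison with $\beta$.} Let $U\in\cP$, $|z|\le r$ and $y\ge1/L$. We have $|\tilde f_i-f_i|\le2|\Delta_i|f_i^{1/2}+\Delta_i^2$, so Lemma~\ref{lem:division} and \eqref{eq:close} give $|\int U_z\,d(\tG-G)|\le CL^5$. Set $S(z)=\int U(s)(s-z)^{-1}d\tG(s)$. The identity $U(s)/(s-z)=U(z)/(s-z)+U_z(s)$ and the bound $\int U\,dG\le1$ show that
\[
S(z)=U(z)D(z)+O(L^5).
\]
At $z_1=\ii/L$ we have $|D|\le2L$, and $|U|\le L^C$ by \eqref{eq:axis}. Hence $|S(z_1)|\le L^C$. Because $U\ge0$, taking imaginary parts gives $\int U(s)(1+s^2)^{-1}d\tG(s)\le L^C$. This in turn bounds
\[
|S(z)-S(z_1)|\le|z-z_1|\int\frac{U(s)\,d\tG(s)}{|s-z|\,|s-z_1|}\le L^C .
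\]
Therefore $|U(z)D(z)|\le L^C$, and
\begin{equation}\label{eq:Dbeta}
|D(z)|\le L^Ce^{-\beta(z)}\qquad(|z|\le r,\ y\ge1/L).
\end{equation}

\emph{Step 2: removing the factor $L^C$.} Fix $\varepsilon\in(0,1/2)$ and apply Theorem~\ref{thm:linear} with $\varepsilon/2$. The transforms $m$ and $\widetilde m$ map the upper half-plane to itself, so $\Psi=e^{\ii\widetilde m}-e^{\ii m}$ satisfies $|\Psi|\le\min(2,|D|)$. By \eqref{eq:Dbeta} and $\Omega\le CL$, we have $\log|\Psi|\le-(1-\varepsilon/2)\Omega y+C\log L$ on the semicircle of radius $2\rho$. For large $N$, Lemma~\ref{lem:disc} gives $|\Psi|\le3e^{-(1-\varepsilon)\Omega y}$ on $|z|\le\rho$.

In this region $\Ima m$ is bounded, because $g$ is. Hence $|e^{\ii D}-1|\le Ce^{-(1-\varepsilon)\Omega y}$. Choose $A$ so that the right side is at most $1/2$ when $\Omega y\ge A$. On the connected set $\{|z|\le\rho,\ \Omega y\ge A\}$, the function $D+\ii\log e^{\ii D}$, with the principal logarithm, is continuous and takes values in $2\pi\mathbb Z$. It vanishes at $\ii\rho$ by \eqref{eq:Dbeta}. Consequently
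\begin{equation}\label{eq:Dsharp}
|D(z)|\le Ce^{-(1-\varepsilon)\Omega y}\qquad(|z|\le\rho,\ \Omega y\ge A).
\end{equation}

\emph{Step 3: a smoothed tail probability.} Let $\eta$ be a smooth cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Define
\[
\psi_i(u)=\int_0^\infty\eta(\omega L^{-1/4})\,e^{-\rho\omega+v_i\omega^2/2}\,\frac{\sin\omega u}{\omega}\,d\omega .
\]
Then $\psi_i*\phi_{v_i}(s)=\arctan(s/\rho)+O(e^{-\rho L^{1/4}})$ uniformly in $s$. Two integrations by parts give $|\psi_i'(u)|\le e^{C\sqrt L}/(1+u^2)$. Average $\int\psi_i\,d(\widetilde F_i-F_i)=-\int\psi_i'\,(\widetilde F_i-F_i)$ over $i$ and use \eqref{eq:close}. The result is
\begin{equation}\label{eq:pin}
\int\arctan(s/\rho)\,d(\tG-G)(s)=o(1/L).
\end{equation}

Let $\mu_N$ and $\nu_N$ be the images of $\tG$ and $\tG-G$ under $s\mapsto\Omega s$, multiplied by $\Omega/g(0)$. For fixed $u$ and fixed $y\ge A$,
\begin{align*}
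\Pi_y*\nu_N(u)&=\frac{\Ima D((u+\ii y)/\Omega)}{\pi g(0)},\\
\int\arctan\frac sy\,d\nu_N(s)&=\frac\Omega{g(0)}\Big\{\int_{y/\Omega}^\rho\Rea D(\ii s)\,ds+\int\arctan\frac s\rho\,d(\tG-G)(s)\Big\}.
\end{align*}
By \eqref{eq:Dsharp} and \eqref{eq:pin}, both have modulus at most $Ce^{-(1-\varepsilon)y}+o(1)$.

\emph{Step 4: the limiting measure.} By (A2), $\Pi_y*(\mu_N-\nu_N)(u)\to1$. Thus the measures $(1+u^2)^{-1}d\mu_N$ have bounded mass. Pass to a subsequence that attains the upper limit in question and along which these measures converge weakly on $\R\cup\{\infty\}$. An atom at infinity would make the limit of $\Pi_y*\mu_N(0)$ unbounded in $y$, so there is none. Write the limit as $(1+u^2)^{-1}d\mu$ and put $d\nu=d\mu-du$. For each $\varepsilon$,
\begin{equation}\label{eq:gap}
\|\Pi_y*\nu\|_\infty\le Ce^{-(1-\varepsilon)y}\qquad(y\ge A).
\end{equation}
In particular, $|\nu|$ has uniformly bounded mass on unit intervals.

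We claim that $\int\varphi\,d\nu=0$ whenever $\varphi\in L^1$ has Fourier transform supported in $[-1,1]$. For such $\varphi$ we have $\int|\varphi|\,d|\nu|\le C\|\varphi\|_1$, since $\varphi$ is reproduced by convolution with a fixed Schwartz function. By dilation we may therefore assume that the support lies in $[-\kappa,\kappa]$ with $\kappa<1$. Take $\kappa<\kappa'<1-\varepsilon$ and a smooth $\eta_1$ that equals one on $[-\kappa,\kappa]$ and vanishes outside $[-\kappa',\kappa']$. Let $k_y$ have Fourier transform $\eta_1(\omega)e^{y|\omega|}$. Then $\varphi=\varphi*k_y*\Pi_y$. Bounding $\|k_y\|_1$ by the $L^2$ norms of this transform and its derivative gives $\|k_y\|_1\le C(1+y)e^{\kappa'y}$. Letting $y\to\infty$ in \eqref{eq:gap} proves the claim.

\emph{Step 5: conclusion.} After subtracting a constant, $h=a\sgn$ outside a compact set. Let $V$ be admissible in the definition of $B(h)$, with $V-h\in L^1$. Put $K_y=2\Pi_y-\Pi_{2y}$ and
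\[
s_y(u)=(\sgn*K_y)(u)=\frac2\pi\Big(2\arctan\frac uy-\arctan\frac u{2y}\Big)=\sgn u+O(|u|^{-3}).
\]
Step 3 gives $\limsup|\int s_y\,d\nu_N|\le Ce^{-y/2}$. Let $h^*\le V$ be the upper semicontinuous envelope of $h$. Weak convergence, (A2) and the positivity of $\mu$ give
\[
\limsup\int(h-as_y)\,d\nu_N\le\int(h^*-as_y)\,d\nu\le\int(V-h)\,du+\int(V-as_y)\,d\nu .
\]
Finally, write
\[
V-as_y=(V-V*K_y)+(V-a\sgn)*K_y .
\]
The first term is in $L^1$ and, by the Paley--Wiener theorem, has spectrum in $[-1,1]$. Its $\nu$-integral is therefore zero. By \eqref{eq:gap}, the second term has $\nu$-integral of modulus at most $C\|V-a\sgn\|_1e^{-y/2}$. Letting $y\to\infty$ yields $\limsup\int h\,d\nu_N\le\int(V-h)$. Taking the infimum over $V$ completes the proof.
\end{proof}

\subsection{Tail Probabilities and Quantiles}

Beurling's theorem states that the least value of $\int(V-\sgn)$ over entire majorants of type $2\pi$ is $1$, and that a majorant bounded on $\R$ attains it \citep{Vaaler1985}. After rescaling,
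\[
B(1_{(-\infty,u]})=B(-1_{(-\infty,u]})=\pi\qquad\text{for every }u .
\]
This determines the optimal lengths.

\begin{theorem}[Shortest Honest Intervals]\label{thm:length}
Assume \textup{(A1)} and \textup{(A2)}, fix $\alpha\in(0,1/2)$ and $\varepsilon>0$, and put $w_N=2\pi g(t)/\Omega_N$.
\begin{itemize}
\item[(a)] The interval for $G(t)$ obtained from $\cC_N$ is honest, and its length is at most $(1+\varepsilon)w_N$ with $P_G$-probability tending to one.
\item[(b)] Every honest interval $\cI_N$ for $G(t)$ satisfies
\[
\liminf P_G\{|\cI_N|\ge(1-\varepsilon)w_N\}\ge1-2\alpha,\qquad \liminf E_G|\cI_N|/w_N\ge1-\alpha .
\]
\item[(c)] If any interval has $|\cI_N|/w_N\to0$ in $P_G$-probability, then its worst-case coverage of the tail probability tends to zero.
\end{itemize}
Statements \textup{(b)} and \textup{(c)} remain true when coverage is considered only over PGM densities, that is, finite mixtures of equally spaced normal components with standard deviation a fixed multiple of the spacing, on arbitrary grids. Statement \textup{(a)} and the first inequality in \textup{(b)} also hold for the quantile of level $p=G(t)$, with $2\pi/\Omega_N$ in place of $w_N$.
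\end{theorem}

\begin{proof}
Part (a) follows from Theorems~\ref{thm:set} and~\ref{thm:universal}(b). Theorem~\ref{thm:universal}(a) provides $G_N^+$ and $G_N^-$ with $G_N^+(t)-G_N^-(t)\ge(1-o(1))w_N$. By convexity of squared Hellinger distance, the data laws under all mixtures of $G_N^+$ and $G_N^-$ are within $o(1)$ of $P_G$ in total variation.

Under $P_G$, an honest interval therefore contains any given point of $[G_N^-(t),G_N^+(t)]$ with probability at least $1-\alpha-o(1)$. Applying this at the two endpoints gives the first inequality in (b). Integrating over the points, as in \citet{Pratt1961}, gives the second. For (c), the coverage averaged over these mixtures is at most $E_G\min(1,2|\cI_N|/w_N)+o(1)$, which tends to zero.

For fixed $N$, shift $G_N^\pm$ slightly to the left and approximate both by PGM densities on a common, much finer grid. The tail probabilities and the data laws change by arbitrarily little, and mixtures of the two approximants are again PGM densities. This proves the assertion about PGM densities.

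For quantiles, note that $G(t+u/\Omega)=p+\{u+o(1)\}g(t)/\Omega$, and apply Theorem~\ref{thm:universal} with $h=\pm1_{(-\infty,u]}$. Part (b), with $u=\pm(1+\varepsilon)\pi$, confines the quantiles of all members of $\cC_N$ to $t\pm(1+\varepsilon)\pi/\Omega$. Part (a), with $u=\pm(1-\varepsilon)\pi$, gives two indistinguishable distributions whose quantiles are at least $2(1-\varepsilon)\pi/\Omega$ apart.
\end{proof}

Two further examples explain the term resolution. An integrable $V$ of type at most one satisfies $\int V=2\pi\sum_kV(2\pi k)$. It follows that $B(1_{\{0\}})=2\pi$, attained by $\{\sin(u/2)/(u/2)\}^2$, and that $B(-1_{(0,2\pi)})=2\pi$, attained by zero. Thus the data cannot exclude that a proportion of about $w_N$ of the effects equal $t$ exactly. Nor can they exclude that a window of length $2\pi/\Omega_N$ beside $t$ is almost empty.

\subsection{Dependent Effect Sizes}

Estimates often come in clusters, such as several outcomes measured on one sample. Suppose that the clusters are independent and that each $Y_i$ has marginal density $G*\phi_{v_i}$, while the dependence within clusters is arbitrary. We keep only the most precise estimate in each cluster.

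\begin{theorem}[Unknown Within-Cluster Dependence]\label{thm:cluster}
Assume \textup{(A1)} and \textup{(A2)}, and let each cluster contain at most $k\le L^C$ estimates. The intervals computed from the retained estimates are honest. They satisfy the length bounds in Theorem~\ref{thm:length}(a) with the resolving frequency $\Omega_N$ of all $N$ estimates treated as independent.
\end{theorem}

\begin{proof}
The retained estimates are independent, so the preceding theorems apply to them. Their class $\cE'$ is contained in $\cE$. Conversely, take $U\in\cE$. In a cluster with smallest variance $v$, put $\psi=\sum_i\psi_i*\phi_{v_i-v}$, summing over that cluster. Then $|\psi|\le k$, and Jensen's inequality gives $\int\psi^2\,(G*\phi_v)\le k\sum_i\int\psi_i^2f_i$. Hence $U/k\in\cE'$. The two functions $\beta$ thus differ by at most $\log k=O(\log L)$. By Theorem~\ref{thm:linear}, the ratio of the two resolving frequencies tends to one.
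\end{proof}

\section{Application: Normal, Mixture, and Skewed Effects}

\subsection{Evaluating the Resolving Frequency}

It remains to compute $\Omega_N$. We treat four families, which include the three effect distributions simulated by \citet{Sui2026}.

\begin{theorem}[Explicit Resolving Frequencies]\label{thm:explicit}
Assume \textup{(A1)} and \textup{(A2)}, and let $G$ have a density $g$ on $\R$.
\begin{itemize}
\item[(a)] \emph{Heavy tails.} If $\inf_xg(x)e^{x^2/2s^2}>0$ for every $s>0$, then $\Omega_N\sim T_N$.
\item[(b)] \emph{Gaussian tails.} Suppose that $\inf_xg(x)e^{x^2/2s^2}>0$ for $0<s<\sigma$ and that $\int e^{x^2/2s^2}dG<\infty$ for $s>\sigma$. Suppose also that all $v_i\ge v>0$ and that, for each $\varepsilon>0$, there are $N^{1-o(1)}$ studies with $v_i\le v+\varepsilon$. Then
\[
\Omega_N^2\sim\frac{2\log N}{\sigma^2\,\gamma\artanh\gamma},\qquad
\gamma=\sqrt{1-\Big(\frac{\sigma^2}{\sigma^2+v}\Big)^2}.
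\]
\item[(c)] \emph{Bounded effects.} If $G$ is supported on $[a,b]$ and $g$ is bounded away from zero on compact subsets of $(a,b)$, then
\[
\Omega_N\sim\frac{\log N}{\sqrt{(t-a)(b-t)}\,\log\log N}.
\]
\item[(d)] \emph{Effects bounded on one side.} If $G$ is supported on $[a,\infty)$ and $g(x)\ge ce^{-Cx^2}$ on $[a',\infty)$ for some $a'<t$, then $\Omega_N\asymp(\log N)^{3/4}$.
\end{itemize}
\end{theorem}

\begin{proof}
The hypotheses are unaffected by translation, so take $t=0$ and put $z_N=\ii L^{-1/4}$. An error of $O(\log L)$ in $\beta(z_N)$ does not affect the conclusions. We use one device for each direction.

For upper bounds, take a disc or ellipse of diameter $O(\sqrt L)$ with a real slit, such that $z_N$ is at distance at least $L^{-1/4}$ from the boundary. Suppose that $\Theta$ is bounded and analytic in the slit domain, that $|\Theta|\le Cg$ on both sides of the slit, and that $e^\beta|\Theta|\le C$ on the outer boundary. Cauchy's formula for $U\Theta$, with $U\in\cP$, gives
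\begin{equation}\label{eq:upper}
\beta(z_N)\le-\log|\Theta(z_N)|+O(\log L).
\end{equation}

For lower bounds, let $U$ be entire and real on $\R$, with $|U(z)|\le Ke^{\lambda y^2}$ for some $\lambda<1/(2w)$. Define $\psi(u)=E\,U(u+\ii\sqrt wZ)$, where $Z$ is standard normal. The mean value property gives $U=\psi*\phi_w$, and $\|\psi\|_\infty\le CK$. If $n_0$ studies have $v_i\le w$, take $\psi_i=\psi*\phi_{w-v_i}/n_0$ for those studies and $\psi_i=0$ for the others. Jensen's inequality shows that
\begin{equation}\label{eq:lower}
\|\psi\|_\infty\le Cn_0\ \text{ and }\int\psi^2\,(G*\phi_w)\le Cn_0\quad\Longrightarrow\quad U\in C\cE .
\end{equation}

\emph{(a)} The lower bound is in Theorem~\ref{thm:linear}. For the upper bound, take $s^2>\overline v$, $\omega=T_N(1-\overline v/s^2)^{-1/2}$ and $\Theta(z)=\exp(\ii\omega z-z^2/2s^2)$. Write $U\in\cP$ as $\sum_iU_i$, with $U_i=\psi_i*\phi_{v_i}$ as in \eqref{eq:growth}. Apply Cauchy's formula to $U_i\Theta$ in the strip $0<y<v_i\omega$. Since $e^{-x^2/2s^2}\le Cg(x)$, on the upper edge we have
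\[
\int|U_i\Theta|\le C\exp\{-v_i\omega^2(1-v_i/s^2)/2\}\int|\psi_i|f_i\le Ce^{-v_iT_N^2/2}\|\psi_i\|_{L^2(f_i)} .
\]
These bounds sum to at most $C$. The lower edges combine into the Cauchy integral of $U\Theta$, and $\int_\R U|\Theta|\le C$. Thus \eqref{eq:upper} holds and $\Omega\le(1+o(1))\omega$. Now let $s\to\infty$.

\emph{(b)} The formula is continuous in $(\sigma,v)$, and by Theorem~\ref{thm:linear} we may change the unit of measurement. It therefore suffices to prove the upper bound with $\sigma=1$ when $g\ge ce^{-x^2/2}$ and all $v_i\ge v$. Likewise, it suffices to prove the lower bound with $\sigma=1$ when $\int e^{x^2/2}dG<\infty$ and $n_0=N^{1-o(1)}$ studies have $v_i\le w$ for some $w<v$.

Define $\xi>0$ by $\cosh2\xi=1+v$ and put $\kappa=\coth2\xi$. Then $\gamma=\tanh2\xi$, and the claimed value of $\Omega^2$ is $\kappa L/\xi$. For $s>0$ let
\[
Q_s(z)=\frac{x^2}2(1-\kappa\tanh s)+\frac{y^2}2(\kappa\coth s-1).
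\]
Direct calculation gives
\[
Q_\xi(z)=\frac{x^2}{2(2+v)}+\frac{y^2}{2v},\qquad Q_{2\xi}(z)=\frac{y^2}{2v(2+v)} .
\]

For the upper bound, \eqref{eq:growth} and Jensen's inequality express $U\in\cP$ as $\psi*\phi_v$ with $\int\psi^2\,(G*\phi_v)\le2N$. We have $G*\phi_v\ge c\,\phi_{1+v}$, so the Cauchy--Schwarz inequality gives $|U(z)|\le C\sqrt N\,e^{Q_\xi(z)}$. Let $n=\lceil L/(2\xi)\rceil$ and $R^2=2n/\kappa$. For $z=R\cosh\zeta$ with $s=\Rea\zeta>0$, define
\[
\Theta(z)=\exp\Big(-\frac{z^2}2+\frac{\kappa R^2}4\sinh2\zeta-n\zeta\Big).
\]
This is single-valued and analytic off $[-R,R]$, and $\log|\Theta|=-Q_s(z)-ns$. On the slit, $|\Theta|=e^{-x^2/2}$. On the ellipse $s=\xi$, we have $|U\Theta|\le C\sqrt Ne^{-n\xi}\le C$. At $z_N=\ii y$ we have $\sinh s=y/R$, so $-\log|\Theta(z_N)|=\kappa Ry+O(1)$. By \eqref{eq:upper}, $\Omega\le(1+o(1))\kappa R$, and $\kappa^2R^2\sim\kappa L/\xi$.

For the lower bound, let $\mathsf H_k$ be the orthonormal Hermite polynomials for $\mathcal N(0,1)$. Choose an even $k$ with $4k\xi=\log n_0+O(1)$, and put
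\[
U(z)=e^{-(\kappa-1)z^2/2}\,\mathsf H_k(\sqrt\kappa z)^2 .
\]
Mehler's formula states that
\[
\sum_{j\ge0}e^{-2js}|\mathsf H_j(z)|^2=(1-e^{-4s})^{-1/2}\exp\Big\{\frac{x^2}2(1-\tanh s)+\frac{y^2}2(\coth s-1)\Big\}.
\]
Hence $|U(z)|\le(1-e^{-4s})^{-1/2}e^{2ks+Q_s(z)}$ for every $s>0$. We use three values of $s$.

Taking $s=1/k$ gives $\int U\,dG\le C\sqrt k$. Taking $s=2\xi$ gives $\|\psi\|_\infty\le Cn_0$. For the $L^2$ norm, shift the contour in the definition of $\psi$ to obtain, for any real $x$,
\[
\psi(u)=\frac1{\sqrt{2\pi w}}\int U(x+\ii y)\,e^{(x+\ii y-u)^2/2w}\,dy .
\]
Taking $s=\xi$ and minimizing over $x$ gives
\[
\psi(u)^2\le Cn_0\,e^{u^2/(2+v+w)}\le Cn_0\,e^{u^2/(2+2w)} .
\]
The last exponential has integral $\sqrt{1+w}\int e^{x^2/2}dG$ against $G*\phi_w$. By \eqref{eq:lower}, $U/(C\sqrt k)\in\cP$.

It remains to bound $U(z_N)$ from below. Jensen's inequality and $E|Z|^{k+1}\ge\sqrt k\,EZ^k$ give
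\[
\sqrt{k!}\,|\mathsf H_k(\ii y)|=E(y+Z)^k=e^{-y^2/2}E\{Z^k\cosh(yZ)\}\ge e^{-y^2/2}\,EZ^k\cosh(\sqrt k\,y).
\]
Also $(EZ^k)^2/k!=2^{-k}\binom k{k/2}\ge1/(k+1)$. Thus $\Omega\ge(2-o(1))\sqrt{\kappa k}$, and $4\kappa k\sim\kappa L/\xi$.

\emph{(c)} Let $\ell$ be the increasing affine map of $[a,b]$ onto $[-1,1]$. Put $J=\ell+\sqrt{\ell^2-1}$, with $|J|>1$ off $[a,b]$. Then $\log|J(z_N)|\sim L^{-1/4}/\sqrt{-ab}$. On the circle $|z|=\sqrt{L/\log L}$, we have $\log|J|\sim\frac12\log L$, and $\beta\le(\frac12+o(1))L$ by \eqref{eq:growth}. Apply \eqref{eq:upper} with $\Theta=J^{-n}$ for a suitable integer $n\sim L/\log L$, using a compact subinterval of $(a,b)$ in place of $[a,b]$. Letting the subinterval increase to $(a,b)$ gives the upper bound.

For the lower bound take $U(z)=e^{-z^2/4\overline v}\{(J^k+J^{-k})/2\}^2$, where the expression in braces is the Chebyshev polynomial of degree $k$ in $\ell(z)$. Then $U\ge0$ on $\R$ and $U\le1$ on $[a,b]$. Moreover,
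\[
|U(z)|\le\{C(1+|z|)\}^{2k}e^{(y^2-x^2)/4\overline v}\le(Ck)^ke^{3y^2/8\overline v}.
\]
We can choose $k\sim L/(2\log L)$ with $(Ck)^k\le\sqrt N$. Then \eqref{eq:lower}, with $w=\overline v$ and $n_0=N$, gives $U/C\in\cP$. Hence $\Omega\ge(2-o(1))k/\sqrt{-ab}$.

\emph{(d)} Use the disc $|z-a'|<\sqrt L$, slit along $[a',\infty)$. Let $\zeta=\sqrt{z-a'}$ with $\Ima\zeta>0$, and for a large constant $A$ put
\[
\Theta(z)=\exp(-A\zeta^4+8\ii AL^{3/4}\zeta).
\]
On the slit, $|\Theta|=e^{-A(x-a')^2}\le Cg$. On the circle, $\zeta=L^{1/4}e^{\ii\vartheta}$ with $0\le\vartheta\le\pi$, and
\[
\log|\Theta|=-AL(\cos4\vartheta+8\sin\vartheta)\le-AL .
\]
There $\beta\le CL$ by \eqref{eq:growth}. Since $\Ima\zeta\le CL^{-1/4}$ at $z_N$, \eqref{eq:upper} gives $\Omega\le CL^{3/4}$.

For the lower bound take the entire function $U(z)=e^{-z^2/4\overline v}\cos^2(\lambda\sqrt{z-a})$, where $\lambda=cL^{3/4}$. It is nonnegative on $\R$ and at most one on $[a,\infty)$. Young's inequality gives $|U(z)|\le C\exp(C\lambda^{4/3}+3y^2/8\overline v)$. For small $c$, \eqref{eq:lower} shows that $U/C\in\cP$. Finally, $\log|U(z_N)|\ge c\lambda L^{-1/4}$ for large $N$.
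\end{proof}

\subsection{The Cost of Dropping Normality}

Theorem~\ref{thm:explicit}(b), with $\sigma=\tau$, proves formula \eqref{eq:normal}. As an illustration, take $G=\mathcal N(1,1)$, so that $15.9\%$ of the true effects are negative. With $N=400$ studies of equal variance, the formula gives a length of about $0.28$ when $I^2=80\%$ and about $0.47$ when $I^2=50\%$. These are leading terms of an asymptotic expansion and should not be read as finite-sample bounds. To halve the leading term, $N$ must be replaced by $N^4$.

Part (b) also covers every finite normal mixture, with $\sigma$ the largest component standard deviation. Part (a) covers Student, Laplace and logistic effects, and part (d) covers shifted log-normal and gamma effects. The optimal lengths are of order $(\log N)^{-1/2}$ for normal and bimodal normal-mixture effects, $(\log N)^{-3/4}$ for log-normal effects, and $\log\log N/\log N$ for bounded effects. The set $\cC_N$ attains the right length in each case without being told which case holds. Smoothness of the true density plays no role beyond continuity at $t$, whereas its tails and support matter.

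\section{Discussion}

This paper identifies the precision available to a meta-analyst who makes no assumption about the distribution of true effects. Near any point of positive continuous density, that precision is described by one resolving frequency and one classical extremal problem. The lower bounds apply to all methods, and a single confidence set attains them.

The results clarify what flexible models can deliver. Suppose that a method reduces to the normal model when the effects are normal, in the sense that its intervals then shrink at the parametric rate or at any polynomial rate. By Theorem~\ref{thm:length}(c), its worst-case coverage tends to zero, even among PGM densities. This is compatible with good coverage at particular distributions, such as \citet{Sui2026} observed. It means that the extra precision comes from smoothness built into the method, which the data cannot verify. Reporting a distribution-free interval beside a model-based one would show how much of a conclusion rests on that assumption.

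Several limitations remain. Coverage is guaranteed at every $N$, but the statements about length are first-order limits on a logarithmic scale. The set $\cC_N$ was designed to attain those limits and is likely to be conservative in small samples; we have not studied it numerically. The variances are taken to be known, unrelated to the true effects, and bounded away from zero and infinity. The last condition excludes designs with arbitrarily precise studies, including the gamma variances simulated by \citet{Sui2026}. For effects bounded on one side, Theorem~\ref{thm:length} is exact in terms of $\Omega_N$, but we have evaluated $\Omega_N$ only up to constants. Thresholds at atoms or at edges of the support, and meta-regression with estimated coefficients, require further work.

\end{document}
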